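# The multiplicative coalescent, hubs, and the scaling limit of Euclidean minimal spanning trees in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhamidi, van der Hofstad and Sen derived from the multiplicative coalescent a family of universality classes, indexed by $\tau\in(3,4)$, for critical random graphs with power-law degrees. We show that these classes govern a classical object with neither heavy tails nor independent edges: the Euclidean minimal spanning tree of $n$ standard Gaussian points in $\mathbb R^d$. If $d/\log n\to\infty$, this tree has diameter $n^{\eta+o(1)}$, where $\eta=5/\sqrt3-2\sqrt2$. After rescaling its graph metric, it converges in the Gromov–Hausdorff sense to a compact real tree of Minkowski dimension $\sqrt2+\sqrt3$. The limit is the spanning tree of the multiplicative coalescent with $\tau=3.93\ldots$ More generally, the densities proportional to $\exp(-|v|^p)$, $0<p<9/4$, realize every $\tau\in(3,4)$ exactly once.

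## 1. Introduction and results

The large-scale geometry of a minimal spanning tree (MST) is decided in the critical window of the associated percolation process. On the complete graph with i.i.d. weights, distances are of order $n^{1/3}$ and the scaling limit has dimension $3$ [1, 2]. Random cubic graphs have the same limit, up to a constant [3].

For networks with degree exponent $\tau\in(3,4)$, physicists predicted different exponents [10]. Bhamidi, van der Hofstad and Sen [7] constructed the corresponding limits of critical components, and named the MST and universality as their two goals. Bhamidi and Sen [8] then proved Gromov–Hausdorff convergence of the MST for a rank-one random graph. These MST theorems all assume independent edge weights, and in [7, 8] the exponent $\tau$ is part of the input.

This paper treats the MST of a random point cloud, which is the tree that underlies single-linkage clustering.

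**Contributions of this paper:**

(i) **Gaussian samples.** We find the scaling limit whenever $d\gg\log n$. We know of no published scaling limit in the graph metric for a Euclidean MST in dimension at least two.

(ii) **General theory.** Every class $\tau\in(3,4)$ arises from a point cloud with all moments finite. The value of $\tau$ comes from an eigenvalue problem.

(iii) **Proof techniques.** We do not analyze a giant component or use independence of edges. The proof rests on counting subgraphs with at most one cycle and on a monotonicity property of Prim's algorithm.

**Organization of the paper:** Sections 1.1 and 1.2 state the results, Section 2 defines the limits, and Section 3 discusses related work and the method. The proofs occupy Sections 4–7. Section 8 lists what remains open.

**Notation:** We write $\Rightarrow$ for convergence in distribution and "whp" for "with probability tending to one". Constants $c,C>0$ may depend on parameters held fixed, but never on $n$ or on the scale parameter $N$. We write $f\asymp g$ if $cg\le f\le Cg$. Paths are self-avoiding, and we ignore rounding of large numbers.

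### 1.1. Gaussian samples

#### 1.1.1. Model formulation

Let $X_1,\dots,X_n$ be i.i.d. points in $\mathbb R^d$, where $d=d(n)$. Let $M_n$ be their spanning tree of least total Euclidean length. We give $M_n$ its graph metric $\operatorname{dist}$, in which each edge has length one. For $r>0$, the space $rM_n$ has metric $r\cdot\operatorname{dist}$.

#### 1.1.2. Motivation and known results

For uniform points in a cube, Penrose [16] proved that the degree distribution of $M_n$ approaches that of the complete-graph MST as $n\to\infty$ and then $d\to\infty$. This suggests the exponent $1/3$ in high dimension.

When $d\gg\log n$, however, points slightly closer to the centre than usual are near neighbours of very many others. This effect is called *hubness* [15, 17]. We show that it changes the universality class.

#### 1.1.3. Our results

The trees $\mathcal M_\tau$ are defined in Section 2.2.

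**Theorem 1.1 (Gaussian samples).** *Let the $X_i$ be standard Gaussian, and suppose $d/\log n\to\infty$. There is a deterministic sequence $\ell_n=n^{\eta+o(1)}$, with $\eta=5/\sqrt3-2\sqrt2=0.0583\ldots$, such that*
$$\ell_n^{-1}M_n\Rightarrow\mathcal M_\tau,\qquad \tau=3+\frac2{\sqrt2+\sqrt3-1},$$
*in the Gromov–Hausdorff topology. Almost surely, the limit is a compact real tree of Minkowski dimension $\sqrt2+\sqrt3$.*

### 1.2. All exponents $\tau\in(3,4)$

Let the $X_i$ have density proportional to $\exp(-|v|^p)$, where $|\cdot|$ is the Euclidean norm. Put
$$a=p^{-1/2},\quad \sigma=\sqrt{1+4a^2},\quad \Delta=\sigma+2a,\quad \eta=\frac1{\sigma\Delta^2},\quad \tau=3+\frac2{\Delta-1},\quad\theta=\frac1{\tau-1}. \tag{1.1}$$
Then $1-2\theta=1/\Delta=\sigma-2a$. The conditions $p<9/4$, $\Delta>3$, $\tau<4$ and $\theta>1/3$ are equivalent.

Number the points in order of increasing norm. Let $R_n(i,j)$ be the least $r$ such that points $i$ and $j$ are joined by a chain of sample points with steps of length at most $r$. These radii form the single-linkage dendrogram.

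**Theorem 1.2.** *Let $0<p<9/4$ and $d/\log n\to\infty$. There are deterministic $\ell_n=n^{\eta+o(1)}$ and $r_n>0$ with the following properties.*

*(a) $\ell_n^{-1}M_n\Rightarrow\mathcal M_\tau$ in the Gromov–Hausdorff topology.*

*(b) In the sense of finite-dimensional distributions,*
$$\frac{\ell_n\sqrt{2d\log n}}{\sigma}\Big(\frac{R_n(i,j)^2}{r_n^2}-1\Big)_{i<j}\Rightarrow\big(W(i,j)\big)_{i<j},$$
*where $W$ is the array of coalescence times defined in Section 2.2.*

*(c) Almost surely, $\mathcal M_\tau$ has Minkowski dimension $\Delta=(\tau-1)/(\tau-3)$.*

Theorem 1.1 is the case $p=2$. In very high dimension, spherical symmetry can be dropped.

**Corollary 1.3.** *Let the coordinates of the $X_i$ be i.i.d. with a fixed law of mean $0$, variance $1$ and fourth moment $\kappa\in(25/9,\infty)$. There is a sequence $d_0(n)$ such that, if $d\ge d_0(n)$, then Theorem 1.2(a) holds with $a=\frac12\sqrt{\kappa-1}$ in (1.1).*

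## 2. Definitions and limit objects

### 2.1. Spanning trees and Poisson processes

For a finite graph with distinct edge lengths, we use three standard facts.

- **(T1)** Prim's algorithm builds the MST from any vertex $v$ by repeatedly adding the shortest edge that leaves the invaded set. If $v$ is joined to a set $A$ by edges of length at most $r$, the algorithm uses only such edges until it reaches $A$.
- **(T2)** Write $P\prec P'$ if the longest edge of $P\triangle P'$ belongs to $P'$. The tree path between two vertices is the $\prec$-least path between them.
- **(T3)** After some vertices are deleted, tree edges between the remaining vertices are still tree edges.

Let $\omega$ be a Poisson process with finite diffuse intensity $\mu$. The *Mecke formula* states that, summing over distinct points,
$$\mathbb E\sum_{z_1,\dots,z_k\in\omega}f(z_1,\dots,z_k,\omega)=\int\mathbb E f(z_1,\dots,z_k,\omega\cup\{z_1,\dots,z_k\})\,d\mu^{k}.$$
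The *Harris inequality* states that bounded decreasing functions of $\omega$ are positively correlated. See [13] for both.

### 2.2. The spanning tree of the multiplicative coalescent

Let $\Gamma_1<\Gamma_2<\cdots$ be a unit-rate Poisson process on $(0,\infty)$, and put $c_i=\Gamma_i^{-\theta}$. Almost surely $(c_i)\in\ell^3\setminus\ell^2$, which is the part of the Aldous–Limic entrance boundary [5] studied in [7]. For $N>0$, set
$$V_N=\{i:\Gamma_i\le N\},\qquad \Sigma_N=\sum_{i\in V_N}c_i^2,\qquad g_N=\int_0^N x^{-2\theta}dx=\Delta N^{1/\Delta}.$$

Between each pair $i,j\in V_N$, let edges arrive at rate $c_ic_j$. The component masses then form a multiplicative coalescent. Let $\mathcal T^N$ be the MST with respect to arrival times, and let $u^N(i,j)$ be the time at which $i$ and $j$ become connected. Define
$$D^N(i,j)=\operatorname{dist}_{\mathcal T^N}(i,j)/\Sigma_N,\qquad W^N(i,j)=g_N-1/u^N(i,j).$$
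The normalization of distances is that of [7, Theorem 1.8] for the weights $c_i/\Sigma_N$.

**Proposition 2.1.** *As $N\to\infty$, $(\Gamma,D^N,W^N)$ converges in distribution, in the product topology, to a limit $(\Gamma,D,W)$. The completion $\mathcal M_\tau$ of the pseudometric space $(\mathbb N,D)$ is almost surely a compact real tree.*

We prove this together with Theorem 1.2.

## 3. Discussion

### 3.1. Where the heavy tail comes from

Conditionally on the norms of the points, the probability that two points are close defines a kernel. As in [9], criticality means that this kernel has top eigenvalue $1$. Its positive eigenfunction $\varphi$ plays the role of the vertex weights in [7].

Although the norms differ very little, $\varphi$ amplifies these differences greatly. At the $i$th most central point it is asymptotically proportional to $\Gamma_i^{-\theta}$. This power law describes only the most central points, which explains why $\eta$ is smaller than the rank-one exponent $(\tau-3)/(\tau-1)$.

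### 3.2. Related work

The closest result is [8], whose limit trees come from the same coalescent and have the same dimension. We do not use its theorems. The planar lattice limit in [11] concerns the embedded tree rather than its graph metric.

Sparse geometric graphs on the sphere are close in total variation to Erdős–Rényi graphs when $d\gg\log^{36}n$ [14]. That model has no hubs, and our argument needs no such comparison.

### 3.3. Overview of the proof

Section 4 finds $\varphi$ and proves diagram bounds in the spirit of Aizenman and Newman [4].

Section 5 replaces the paths between central points by a Poisson process of paths, which turns out to be a multiplicative coalescent. It uses a variant of Janson's inequality [12] and an interpolation form of the Palm approach to Poisson approximation [6].

Section 6 shows that the central points are asymptotically dense in the tree. Deleting high-weight vertices to obtain a subcritical graph is an idea from [7, Section 6], and summing over scales goes back to [1]. The new ingredient is Lemma 6.1, which says that Prim's algorithm favours central points.

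## 4. Proofs: Counting paths

### 4.1. Levels, scores and labels

Put $b=\sqrt{2\log n/d}$, so $b\to0$. Divide all points by $(d/p)^{1/p}$, and write a point as $e^{-abx}U$ with $|U|=1$. We call $x$ its *level*, so that central points have high levels.

The direction $U$ is uniform and independent of $x$. The density of $x$ is proportional to $\exp(-d(abx+e^{-pabx}/p))$. It is log-concave, and its logarithmic derivative is $-2(x+o(1))\log n$, locally uniformly.

Set
$$x_*=2a/\sigma,\qquad \bar x=x-x_*,\qquad \rho=(\sigma-1)/(\sigma+1).$$
Since $\sigma(1-x_*)=1/\Delta<1/3$, we can fix $x^+>1$ such that
$$2ax^+<\sigma,\qquad 3\sigma\bar x^+<x^+. \tag{4.1}$$
Whp all levels lie in $I=[-2,x^+]$, so we condition each point on this event.

Let $\omega$ be a Poisson process whose intensity $\mu$ is $n'=n+n^{0.55}$ times the conditioned law. We work with the MST of $\omega$ until Section 6.4. The intensity $m$ of the levels satisfies
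$$m(x)=n^{1-x^2+o(1)},\qquad(\log m)'(x)=-2(x+o(1))\log n. \tag{4.2}$$

The *score* of a pair $v,w$ is $(1-|v-w|^2/2)/b$. For levels $x,x'$ and directions $U,U'$, the score is at least $s$ exactly when $\langle U,U'\rangle\ge b\xi$, where
$$\xi=e^{ab(x+x')}\Big(s-\frac{2-e^{-2abx}-e^{-2abx'}}{2b}\Big).$$
As a function of $(s,x,x')$, this converges to $s-a(x+x')$, locally in $C^1$.

The variable $\langle U,U'\rangle/b$ has density proportional to $(1-b^2\xi^2)^{(d-3)/2}$. Its tail $Q(\xi)$ therefore satisfies, locally uniformly,
$$Q(\xi)=n^{-\xi_+^2+o(1)}\quad(\xi\in\mathbb R),\qquad (\log Q)'(\xi)=-2(\xi+o(1))\log n\quad(\xi>0). \tag{4.3}$$
Consequently $\sqrt{m(x)m(x')}\,Q(\xi)=n^{E_s(x,x')+o(1)}$, where
$$E_s(x,x')=1-\tfrac12(x^2+x'^2)-(s-a(x+x'))_+^2.$$
On $I^2$, expanding the squares gives
$$E_\sigma(x,x')=-\tfrac12(\bar x^2+\bar x'^2)-a^2(\bar x+\bar x')^2. \tag{4.4}$$

The operator with kernel $Q(\xi)$ on $L^2(I,m)$ has norm $n^{\max E_s+o(1)}$. The upper bound comes from the Hilbert–Schmidt norm, and the lower bound from test functions on short intervals. Hence its norm equals $1$ at some score $s_n\to\sigma$.

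A pair with score $s_n-\sigma t/(2\log n)$ is said to have *label* $t$. Labels increase with length. Let $G_t$ be the graph of pairs with label at most $t$, and let $k_t(x,x')$ be the corresponding kernel $Q(\xi)$.

Fix a small $\delta>0$. Call $(y,t)$ *admissible* if
$$x_*+\delta/2\le y\le x^+,\qquad |t|\le n^{-\delta^2/8}.$$
The estimates in this section are uniform over admissible pairs and over levels. By (4.1), $\xi$ stays in a compact subset of $(0,\infty)$ for such $t$. Thus (4.3) gives
$$\partial_t\log k_t=1-\sigma a(\bar x+\bar x')+o(1),\qquad \partial_x\log k_t=2a\big(\sigma-a(x+x')+o(1)\big)\log n. \tag{4.5}$$

Let $\nu=\nu(y,t)$ be the top eigenvalue of $k_t$ on $L^2([-2,y],m)$, and let $\psi$ be its normalized positive eigenfunction. As above, $\nu=n^{o(1)}$. We extend eigenfunctions to $I$ by the eigenvalue equation. For $(y,t)=(x^+,0)$, where $\nu=1$, we write $\varphi$ for $\psi$.

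### 4.2. The eigenfunction

**Lemma 4.1.** *(a) Any normalized eigenfunction $h$ whose eigenvalue has modulus at least $\nu/2$ satisfies $|h|\sqrt m\le n^{-\sigma\bar x^2/2+o(1)}$ on $I$.*

*(b) For $|\bar x|\le\bar x^+$,*
$$\varphi\sqrt m=n^{-\sigma\bar x^2/2+o(1)},\qquad(\log\varphi)'(x)=(x-\sigma\bar x+o(1))\log n.$$

**Proof.** For $\beta\ge0$, subtract $\beta\bar x'^2/2$ from the right side of (4.4) and maximize over $\bar x'\in\mathbb R$. The maximizer satisfies $|\bar x'|\le|\bar x|$, and the maximum is $-\beta'\bar x^2/2$, where
$$\beta'=1+\frac{2a^2(1+\beta)}{2a^2+1+\beta}.$$
This map is increasing and bounded, and its only nonnegative fixed point is $\sigma$. Its iterates therefore converge to $\sigma$.

Cauchy–Schwarz gives $|h|\sqrt m\le n^{o(1)}$. The eigenvalue equation turns any bound $n^{-\beta\bar x^2/2+o(1)}$ into the same bound with $\beta'$. Iterating an arbitrarily large fixed number of times proves (a).

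By (a), $\varphi^2m$ concentrates at $x_*$ and $\varphi\sqrt m\le n^{o(1)}$. Hence $\varphi\sqrt m$ has integral at least $n^{-o(1)}$ over each neighbourhood of $x_*$. The eigenvalue equation now gives the lower bound $n^{-\beta\bar x^2/2-o(1)}$ with $\beta=1+2a^2$. The same iteration, within $|\bar x|\le\bar x^+$, proves the first part of (b).

Consider the Markov chain with transition density $k_0(x,x')\varphi(x')m(x')/\varphi(x)$. Its stationary density is $\varphi^2m$. For $|\bar x|\le\bar x^+$, its transition density is at most
$$n^{E_\sigma(x,x')+\sigma(\bar x^2-\bar x'^2)/2+o(1)}=n^{-(\sigma+1)^2(\bar x'+\rho\bar x)^2/4+o(1)}. \tag{4.6}$$
Differentiating $\varphi=k_0\varphi$ shows that $(\log\varphi)'(x)$ is the mean of $\partial_x\log k_0$ over one step. Substituting $\bar x'=-\rho\bar x$ into (4.5) finishes the proof. ∎

Let $N(y)=\int_y^{x^+}dm$, with inverse $y(N)$. Define
$$\varphi_N=\varphi(y(N)),\qquad\varepsilon_N=N\varphi_N^2,\qquad\pi(y)=\int_y^{x^+}\varphi^2dm,\qquad\ell=\ell_n=\varphi_1^{-2}.$$
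From now on, scale parameters such as $N$ lie between a fixed positive constant and $N(x_*+\delta/2)$. In this range $y(N)=\sqrt{1-\log_nN}+o(1)$.

**Lemma 4.2.** *There are $1/3<\theta_-<\theta_+<1/2$ such that, for large $n$ and $N\le N'$,*
$$(N'/N)^{\theta_-}\le\varphi_N/\varphi_{N'}\le(N'/N)^{\theta_+}. \tag{4.7}$$
*With $y=y(N)$,*
$$\pi(y)\asymp\varepsilon_N=n^{-\sigma\bar y^2+o(1)},\qquad\int_y^{x^+}\varphi\,dm\le CN\varphi_N,\qquad\int_{-2}^y\varphi^3dm\le CN\varphi_N^3. \tag{4.8}$$
*Moreover $\ell=n^{\eta+o(1)}$, and locally uniformly in $N\in(0,\infty)$,*
$$\sqrt\ell\,\varphi_N\to N^{-\theta},\qquad\ell\,\pi(y(N))\to g_N. \tag{4.9}$$

**Proof.** By (4.2), $N(y)\sim m(y)/(2y\log n)$. Hence
$$-\frac{d\log\varphi_N}{d\log N}=\frac{y-\sigma\bar y}{2y}+o(1).$$
The main term decreases strictly from $1/2$ at $y=x_*$ to $\theta$ at $y=1$. This proves (4.7) and the first limit in (4.9).

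On $[x_*,x^+]$, the logarithmic derivatives of $\varphi m$, $\varphi^2m$ and $\varphi^3m$, divided by $\log n$, converge respectively to
$$-x-\sigma\bar x,\qquad-2\sigma\bar x,\qquad x-3\sigma\bar x.$$
The first gives the bound on $\int\varphi\,dm$. The second gives $\pi(y)\sim\varepsilon_Ny/(\sigma\bar y)$, and hence the second limit in (4.9).

The third is positive by (4.1), which bounds the integral of $\varphi^3m$ over $[x_*,y]$. On $[-2,x_*]$, Lemma 4.1(a) gives $\varphi^3m\le n^{-(1-x^2)/2-3\sigma\bar x^2/2+o(1)}$. This exponent is strictly increasing on $I$, so the remaining integral is negligible.

Finally, Lemma 4.1(b) gives the exponent of $\varepsilon_N$, and $\sigma(1-x_*)^2=\eta$. ∎

### 4.3. Long paths

Let $K^j_{y,t}(v,w)$ be the expected number of $j$-edge paths in $G_t$ between fixed points $v,w$ whose interior points belong to $\omega$ and have levels at most $y$. Let $k^j_{y,t}$ be the corresponding iterate of $k_t$ on levels.

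**Lemma 4.3.** *There is $j_0=n^{o(1)}$ such that, uniformly in $j\ge j_0$ and in points $v,w$ of levels $x,x'\in I$,*
$$K^j_{y,t}(v,w)\sim k^j_{y,t}(x,x')\sim\nu^j\psi(x)\psi(x').$$

**Proof.** Let $h\perp\psi$ be a normalized eigenfunction whose eigenvalue $\nu'$ has modulus at least $\nu/2$. Put $g=h/\psi$. Then
$$\nu-|\nu'|=\frac12\iint k_t(x,x')\psi(x)\psi(x')\big(g(x)-\operatorname{sgn}(\nu')g(x')\big)^2dm\,dm.$$
Let $J=\{|\bar x|\le\alpha\}$ with $\alpha$ small. On $J^2$, (4.4) and Lemma 4.1(a) give $k_t\ge n^{-C\alpha^2-o(1)}\psi\otimes\psi$. Therefore
$$\nu-|\nu'|\ge n^{-C\alpha^2-o(1)}\Big[\int_J\psi^2dm\int_Jh^2dm-\Big(\int_Jh\psi\,dm\Big)^2\Big].$$
The bracket tends to $1$ by Lemma 4.1(a). Since $\alpha$ is arbitrary, the relative spectral gap is at least $n^{-o(1)}$. Also $n^{-C}\le k_t\le1$, which gives $\psi\ge n^{-C}$. The spectral expansion now proves the assertion for $k^j_{y,t}$.

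Next, fix all the levels along a path. Integrating over the interior directions gives the product of the kernels $k_t$, multiplied by the transition density $p_j(U,U')$ of a walk on the sphere. Each step of this walk is uniform in a cap of measure at least $n^{-C}$.

One step acts on spherical harmonics of degree $q\ge1$ as multiplication by the cap average of the normalized Gegenbauer polynomial $P_q$. Laplace's formula states that
$$P_q(r)=\mathbb E\big(r+\mathrm i\sqrt{1-r^2}\,Y\big)^q,$$
where $Y$ is a coordinate of a uniform point of $S^{d-2}$. Thus $|P_q(r)|\le|r|+(d-1)^{-1/2}$. The standard cap bound
$$\mathbb P(\langle U,U'\rangle\ge r)\le e^{-dr^2/2}, \tag{4.10}$$
used with $r=\sqrt b$, shows that the cap average of $|P_q|$ is $o(1)$, uniformly in $q$. It follows that $|p_j-1|\le n^C2^{-j}$. It remains to take $j_0\ge\log^2n$. ∎

**Lemma 4.4.** *Put $\delta_1=(1-\rho)\delta/4$. Then $\psi\le(1+o(1))\varphi$ on $I$, and $\psi\sim\varphi$ on $[x_*,y+\delta_1]\cap I$. Moreover,*
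$$\log\nu(y,t)=(1+o(1))\,t-(1+o(1))\,\pi(y). \tag{4.11}$$

**Proof.** Inner products in this proof are over $[-2,y]$. We have $k_t=e^{O(t)}k_0$, and testing with $\varphi$ gives
$$e^{-C|t|}(1-2\pi(y))\le\nu\le e^{C|t|}.$$
Hence $\nu^{j_0}\to1$. Apply Lemma 4.3 to both sides of $k^{j_0}_{y,t}(x,x)\le(1+o(1))k^{j_0}_{x^+,0}(x,x)$. This gives $\psi\le(1+o(1))\varphi$, and consequently $\langle\psi,\varphi\rangle\to1$.

Integrating $k^{j_0}_{y,t}(x,\cdot)$ against $\varphi$ now shows that $\psi(x)/\varphi(x)$ is asymptotic to the probability that the first $j_0$ steps of the chain in (4.6) land in $[-2,y]$. If $|\bar x|\le\bar y+\delta_1$, then $\rho|\bar x|\le\bar y-\delta_1$. So, for starting points in the stated range, each successive step lands in $\{|\bar x'|\le\bar y\}$ with conditional probability at least $1-n^{-c}$. This proves $\psi\sim\varphi$ there.

By symmetry of $k_0$,
$$(\nu-1)\langle\varphi,\psi\rangle=\langle\varphi,(k_t-k_0)\psi\rangle-\int_y^{x^+}\varphi\cdot(k_0\psi)\,dm,$$
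where the operators integrate over $[-2,y]$. The first term is $(1+o(1))t$ by (4.5), because the measure $\varphi(x)k_0(x,x')\psi(x')\,dm\,dm$ has mass tending to $1$ and concentrates at $(x_*,x_*)$. The last integral is $(1+o(1))\pi(y)$, because $k_0\psi\sim\psi$ and $\pi(y)$ is asymptotically carried by $[y,y+\delta_1]$. ∎

### 4.4. Diagrams with at most one cycle

Put $F(x)=n^{-(1-x^2)/2-\bar x^2/2}$. By (4.4), $k_t\le n^{o(1)}F\otimes F$, and $\|F\|_{L^2(m)}=n^{o(1)}$. Applying this bound to the first and last steps gives
$$\sum_{j<j_0}k^j_{y,t}\le n^{o(1)}F\otimes F. \tag{4.12}$$

Let $H$ be a fixed connected loopless multigraph with $e$ edges and at most one cycle. Give each vertex $h$ a set of levels $J_h\subset I$. A *copy* of $H$ is a subgraph of $G_t$ obtained as follows. Each vertex $h$ is represented by a point with level in $J_h$. The edges are represented by internally disjoint paths, each with at most $L$ edges and with interior levels at most $y$.

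**Lemma 4.5.** *For a suitable factor $n^{o(1)}$, put $\Phi_L=\varphi+n^{o(1)}L^{-1/2}F$.*

*(a) If $\nu(y,t)^L\le C$, the expected number of copies of $H$ is at most*
$$C'L^e\prod_h\int_{J_h}\Phi_L^{\deg h}\,dm.$$
*One vertex may be pinned at a given point. Its integral is then replaced by the value of the integrand.*

*(b) Fix $c>0$. If $L\ge c/\varepsilon_N$ and $N'\ge cN$, then for large $n$,*
$$\Phi_L\le2\varphi\ \text{ on }[x_*,y(N')],\qquad\int_{-2}^{y(N')}\Phi_L^3\,dm\le CN'\varphi_{N'}^3,$$
*with $C$ independent of $c$.*

**Proof.** (a) Fix the path lengths and all levels, and integrate out the directions, starting at the leaves. For a tree, the result is exactly the product of the kernels. A cycle with $j\ge3$ edges contributes the additional factor $p_j(U,U)$. This is at most $2$ when $j\ge j_0$. We claim that it is always at most $n^{o(1)}$.

Suppose $|\langle U_1,U_2\rangle|\le\sqrt b$. A direction $U$ in both caps $\{\langle U,U_i\rangle\ge b\xi_i\}$ satisfies
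$$\langle U,\xi_1U_1+\xi_2U_2\rangle\ge b(\xi_1^2+\xi_2^2).$$
By (4.10), the intersection of the caps has measure at most $n^{-\xi_1^2-\xi_2^2+o(1)}$. So the two-step density between $U_1$ and $U_2$ is at most $n^{o(1)}$. For fixed $U_2$, the remaining $U_1$ have measure at most $2n^{-1/b}$, and all the densities are at most $n^C$. One further step proves the claim, and later steps preserve it.

Now sum over the path lengths. By Lemmas 4.3 and 4.4 and (4.12), each edge of $H$ contributes at most
$$CL\,\varphi\otimes\varphi+n^{o(1)}F\otimes F\le CL\,\Phi_L\otimes\Phi_L.$$
If the cycle has fewer than $j_0$ edges, so do all its constituent paths. Its factor is then absorbed into the term $n^{o(1)}F\otimes F$.

(b) Write $y=y(N)$, so that $y(N')\le y+o(1)$. For $x\in[x_*,y(N')]$,
$$L^{-1/2}F(x)/\varphi(x)\le n^{-\sigma\bar y^2/2+(\sigma-1)\bar x^2/2+o(1)}\le n^{-\bar y^2/2+o(1)}.$$
The exponent of $F^3m$ has derivative $x-3\bar x>0$ on $I$. Thus $\int_{-2}^{y(N')}F^3dm\le n^{o(1)}N'F(y(N'))^3$, and (4.8) completes the proof. ∎

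## 5. Proofs: Convergence of distances between hubs

Let $A_N$ be the set of points of $\omega$ with level above $y(N)$. To a point of level $x$ attach the value $\Gamma=N(x)$. These values form a unit-rate Poisson process on $[0,n']$. In this section, $n\to\infty$ before any other limit is taken.

Fix $K>0$ and call the points of $A_K$ *terminals*. Let $\Psi_n$ record their $\Gamma$-values and, for each pair of terminals, two numbers: their tree distance divided by $\ell$, and $\ell$ times the largest label on their tree path. Let $\Psi^N$ be the restriction of $(\Gamma,D^N,W^N)$ to $V_K$. Both take values in a countable disjoint union of Euclidean spaces. Write $d_{\mathrm P}$ for the Prokhorov distance between laws.

**Proposition 5.1.** $\displaystyle\lim_{N\to\infty}\limsup_{n\to\infty}d_{\mathrm P}(\Psi_n,\Psi^N)=0$.

### 5.1. Connecting the terminals

Consider a measurable family of paths of bounded length. Each path consists of at least one *free* point, possibly together with some fixed points. Let $\Xi(\omega)$ be the set of members whose free points all lie in $\omega$. A member of $\Xi$ is *isolated* if it shares no free point with another member.

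**Lemma 5.2.** $\mathbb P(\Xi=\emptyset)\le\exp(-\mathbb E\,\#\{\text{isolated members of }\Xi\})$.

**Proof.** For a path $\gamma$ whose free points are outside $\omega$, write
$$\Xi(\omega\cup\gamma)=\Xi(\omega)\sqcup\{\gamma\}\sqcup\Xi^\gamma(\omega). \tag{5.1}$$
Let $\Lambda$ be the intensity of $\Xi$, and put $q(s)=\mathbb E(1-s)^{|\Xi|}$. The Mecke formula and the Harris inequality give
$$-q'(s)=\int\mathbb E(1-s)^{|\Xi|+|\Xi^\gamma|}\Lambda(d\gamma)\ge q(s)\int\mathbb P(\Xi^\gamma=\emptyset)\,\Lambda(d\gamma).$$
The last integral is the expected number of isolated members. Integrate over $s\in[0,1]$. ∎

**Lemma 5.3.** $\displaystyle\lim_{\lambda\to\infty}\liminf_{n\to\infty}\mathbb P(A_K\text{ lies in one component of }G_{\lambda/\ell})=1$.

**Proof.** At a cost $\zeta$ in probability, we may assume that all $\Gamma$-values exceed $\zeta$. Take $N>K$, and choose $t$ with $\nu(y(N),t)=1$. By (4.9) and (4.11), $t\sim g_N/\ell$.

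For two terminal positions $v,w$, consider the paths between them in $G_t$ with between $2$ and $T\ell$ edges and interior levels at most $y(N)$. By Lemmas 4.3 and 4.4, their expected number is at least $cT$, where $c=c(K)$. Let $\beta(v,w)$ be the expected number that are not isolated.

A non-isolated path has a detour that starts at an interior point and returns to the path. The path and its detour form a diagram with one cycle and a degree-three vertex of level at most $y(N)$. In Lemma 4.5, each vertex contributes $O(\ell^{-\deg/2})$, and this particular vertex contributes $O(\ell^{-3/2}N^{1-3\theta})$. The powers of $\ell$ cancel, so
$$\iint\beta\,d\mu\,d\mu\le C(K,\zeta,T)\,N^{1-3\theta}.$$

By Lemma 5.2, $v$ and $w$ are disconnected with probability at most $e^{1-cT}+\beta(v,w)$. Integrate over $v,w$, and choose first $T$ and then $N$ large. ∎

### 5.2. Replacing paths by independent paths

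Fix $\lambda>0$, and fix $N_1\ge K$ with $g_{N_1}\ge\lambda+2$. Let $N>N_1$.

A *link* is a path in $G_{\lambda/\ell}$ with at least two edges, with endpoints in $A_N$ and interior levels at most $y(N)$. Let $\Xi$ be the set of links in $\omega$. Given $A_N$, its intensity $\Lambda$ is finite, since $\nu(y(N),\lambda/\ell)<1$ for large $n$. Let $\Pi$ be a conditionally independent Poisson process of links with intensity $\Lambda$. Almost surely, a link of $\Pi$ shares no interior point with any other link.

By (4.12), the expected number of paths of fewer than $j_0$ edges that join two points of $A_N$ in $G_{\lambda/\ell}$ is at most
$$n^{o(1)}\Big(\int_{y(N)}^{x^+}F\,dm\Big)^2=n^{-(1-x_*)^2+o(1)}\to0. \tag{5.2}$$

For a set $Z$ of links, a *route* is a self-avoiding concatenation of links of $Z$. Define $\Psi(Z)$ in the same way as $\Psi_n$, using the $\prec$-least route between each pair of terminals. If some pair has no route, let $\Psi(Z)$ be an isolated state $\partial$. By (T2), (5.2) and Lemma 5.3,
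$$\limsup_n\mathbb P(\Psi_n\ne\Psi(\Xi))\to0\quad\text{as }\lambda\to\infty,\text{ uniformly in }N>N_1. \tag{5.3}$$

**Lemma 5.4.** *As $n\to\infty$ and then $N\to\infty$, the total variation distance between the laws of $\Psi(\Xi)$ and $\Psi(\Pi)$ tends to zero.*

**Proof.** *Truncation.* Consider routes between points of $A_{N_1}$ with no interior point in $A_{N_1}$. By the Mecke formula, they have the same intensity in $\Xi$ and in $\Pi$. Since $\nu(y(N_1),\lambda/\ell)\le e^{-1/\ell}$, the expected number with more than $T\ell$ edges is at most
$$C(N_1\varphi_{N_1})^2\sum_{j>T\ell}e^{-j/\ell}\le C(N_1)e^{-T}.$$
Every route between terminals consists of fewer than $|A_{N_1}|$ such pieces. We may therefore redefine $\Psi$ to use only routes between terminals with at most $T\ell$ edges, which we call *eligible*. The error tends to zero as $T\to\infty$, uniformly in $N$. We again assume that all $\Gamma$-values exceed $\zeta$.

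*Interpolation.* Condition on $A_N$. Let $f$ be a function of $\Psi$ with values in $[0,1]$, regarded as a function of $Z$, and put $\nabla_\gamma f(Z)=f(Z\cup\{\gamma\})-f(Z)$. A subscript $s$ on a set of links denotes independent thinning with retention probability $s$. Set $Z(s)=\Xi_s\cup\Pi_{1-s}$. With the notation (5.1), the Mecke formula gives
$$\frac d{ds}\mathbb Ef(Z(s))=\int\mathbb E\big[\nabla_\gamma f(Z(s)\cup\Xi^\gamma_s)-\nabla_\gamma f(Z(s))\big]\Lambda(d\gamma). \tag{5.4}$$

The expression in brackets has modulus at most $2$. It vanishes unless $Z(s)\cup\Xi^\gamma_s\cup\{\gamma\}$ contains both an eligible route through $\gamma$ and an eligible route through some $\gamma'\in\Xi^\gamma_s$.

Suppose both routes exist. Let $P$ be the part of the first that contains $\gamma$ and runs between consecutive terminals. The distinct links $\gamma,\gamma'$ share an interior point, so $\gamma'$ has an edge that leaves $\gamma$ at an interior point $w$. Follow the second route along this edge until it meets $P$ or a terminal. Call the union of this branch and $P$ a *witness*.

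A witness is a copy of one of finitely many diagrams with at most one cycle. Its marked point $w$ has degree three and level at most $y(N)$. The witness determines $\gamma$, as the link of $P$ through $w$.

*Counting witnesses.* Cut a witness at its points of $A_N$. A piece that contains a branch point consists of points of $\omega\cup\gamma$, since links of $\Pi$ overlap nothing. Every other piece is a whole link, belonging to either $\Xi_s$ or $\Pi_{1-s}$.

The pieces have disjoint interiors. In the Mecke formula, the two possibilities for a whole link therefore have total intensity $s\Lambda+(1-s)\Lambda=\Lambda$. After integrating over $\gamma$ and averaging over $A_N$, the expected number of witnesses is at most the expected number of copies of these diagrams in $\omega$.

We have $\nu(y(K),\lambda/\ell)^{T\ell}\le e^{2\lambda T}$. As in Lemma 5.3, Lemma 4.5 thus bounds the average of the modulus of (5.4) by $C(K,\lambda,\zeta,T)N^{1-3\theta}$. Integrate over $s$ and use $\theta>1/3$. ∎

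### 5.3. Proof of Proposition 5.1

Consider two points of $A_N$ with values $\Gamma_i,\Gamma_j$. Let $\lambda'\le\lambda$ and $r\ge0$, and put $u=1/(g_N-\lambda')$. By Lemmas 4.2–4.4 and (5.2), the $\Lambda$-measure of links between these points with more than $r\ell$ edges and all labels at most $\lambda'/\ell$ converges in probability to
$$c_ic_j\int_r^\infty e^{-(g_N-\lambda')z}dz=c_ic_j\,ue^{-r/u}. \tag{5.5}$$

In the coalescent of Section 2.2, give an edge arriving at time $u$ a length equal to $u$ times an independent $\mathrm{Gamma}(2,1)$ variable. Since
$$\partial_u(ue^{-r/u})=(1+r/u)e^{-r/u},$$
expression (5.5) is the mean number of $ij$-edges that arrive by time $u$ and have length greater than $r$.

Links of $\Pi$ are edge-disjoint, so the $\prec$-order of routes depends only on the largest label of each link. Hence $\Psi(\Pi)$ converges in distribution to $\Psi^N$ with two modifications. Distances in $\mathcal T^N$ are measured with the random lengths, and the value is $\partial$ if $V_K$ is not connected by time $u_\lambda=1/(g_N-\lambda)$.

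The first modification is negligible as $N\to\infty$. In the multigraph at time $u_\lambda$, the expected number of $k$-edge paths with endpoints in $V_{N_1}$ and interior outside $V_{N_1}$ is at most
$$C(N_1)\,u_\lambda^k(g_N-g_{N_1})^{k-1}\le C(N_1)\,u_\lambda(1-2u_\lambda)^{k-1}.$$
So the number of paths between members of $V_K$ is tight, and so is $u_\lambda$ times their largest number of edges.

Given this multigraph without its arrival times, (5.5) shows that the edge lengths are i.i.d. exponential with mean $u_\lambda$. By Chebyshev's inequality, each of these paths has length $u_\lambda k+o_{\mathbb P}(1)$, where $k$ is its number of edges. Finally, $u_\lambda\Sigma_N\to1$ almost surely.

By (5.3) and Lemma 5.4, the second modification has arbitrarily small probability once $\lambda$ and then $N$ are large. The proposition follows. ∎

The Prokhorov metric is complete, so $\Psi_n$ and $\Psi^N$ converge to a common limit. Since $K$ is arbitrary, this proves the first assertion of Proposition 2.1.

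## 6. Proofs: Convergence in the Gromov–Hausdorff topology

### 6.1. Prim's algorithm favours central points

**Lemma 6.1.** *Let $-2\le y<y'<x^+$ and $h\le n^2$, and let $v$ be any point with level in $I$. Run Prim's algorithm on $\omega\cup\{v\}$ from $v$. For large $n$, the probability that it adds $h$ points with levels in $(y,y']$ before adding any point with level above $y'$ is at most*
$$2\big(1-N(y')/N(y)\big)^h.$$

**Proof.** Let $B$ and $A$ be the regions with levels in $(y,y']$ and $(y',x^+]$, and put $q=\mu(A)/\mu(B)$. Condition on the set $\omega_0$ of points outside $A\cup B$.

We run the algorithm in continuous time. Each invaded point carries a ball, initially of radius zero. The balls of smallest radius grow at unit speed, and a point is invaded when a ball reaches it. The $\mu$-measure of the union $S$ of the balls grows continuously.

All points with levels in $I$ have norm in $[1/2,2]$. If $\langle U,w\rangle\le1/2$, then $|RU-w|$ increases with $R\ge1/2$. Suppose this inequality holds for every centre $w$. If $S$ meets the $B$-part of the ray in direction $U$, it must then contain the whole $A$-part of that ray. By (4.10), each centre excludes a set of directions of measure at most $e^{-d/32}$. With at most $|\omega_0|+h+1$ centres, we obtain
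$$\mu(S\cap A)\ge q\,\mu(S\cap B)-\epsilon,\qquad\epsilon=(|\omega_0|+h+1)n'e^{-d/32}. \tag{6.1}$$

Take $z_1,\dots,z_h\in B$ that are invaded in this order when the algorithm runs on $\omega_0\cup\{v,z_1,\dots,z_h\}$. Let $S_i$ be the union of the balls when $z_i$ is reached, and put $m_i=\mu(S_i\cap B)$. By the Mecke formula, the conditional probability in question equals
$$\int e^{-\mu(S_h\cap(A\cup B))}\,\mu(dz_1)\cdots\mu(dz_h),$$
where the integral is over such tuples.

The quantity $m_i$ depends only on $z_1,\dots,z_i$. For fixed $z_1,\dots,z_{i-1}$, continuity of the growth shows that $z_i\mapsto m_i$ maps $\mu$ on $B\setminus S_{i-1}$ to Lebesgue measure on $[m_{i-1},\mu(B)]$. By (6.1), the integral is therefore at most
$$e^\epsilon\int_{0<m_1<\dots<m_h}e^{-(1+q)m_h}\,dm_1\cdots dm_h=e^\epsilon(1+q)^{-h}.$$
Since $d/\log n\to\infty$, we have $\mathbb Ee^\epsilon\le2$ for large $n$. ∎

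### 6.2. From an arbitrary point to level $x_*+\delta$

**Proposition 6.2.** *Let $\delta$ be sufficiently small. With probability $1-O(n^{-2})$, every point of $\omega$ is within tree distance $n^{12\delta}$ of a point with level above $x_*+\delta$. The same holds with $n'$ replaced by $n$.*

**Proof.** The function $\chi(x)=2ax+\sqrt{1-x^2}$ is strictly concave on $[-1,1]$, with a nondegenerate maximum at $x_*$. For small $\delta$, it follows that $\chi(x-4\delta)<\chi(x)$ throughout $[0,x_*+\delta]$.

By compactness, choose $\delta'\in(0,\delta)$, with $(x_*+\delta)/\delta'$ an integer, such that on this interval
$$s(x):=a(2x+\delta')+\sqrt{1-(x+\delta')^2}-\delta'>\chi(x-4\delta).$$
Fix $x\in\{0,\delta',\dots,x_*+\delta-\delta'\}$, and call an edge *short* if its score is at least $s(x)$. Each of the following statements fails with probability $O(n^{-2})$.

(i) *Every point with level above $x$ has a short edge to a point with level above $x+\delta'$.* By (4.2) and (4.3), the number of such edges from a given point is Poisson with mean at least $n^c$.

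(ii) *For a sufficiently large constant $j$, no path of $j$ short edges has all its levels at most $x-4\delta$.* The function $E_{s(x)}$ is symmetric and concave, so its maximum on $[-2,x-4\delta]^2$ is attained on the diagonal. This maximum is negative, because $\chi$ increases on $[-1,x_*]$ and $s(x)>\chi(x-4\delta)$. The expected number of such paths is therefore at most $n^{1-cj+o(1)}$.

(iii) *From every point, Prim's algorithm adds at most $n^{11\delta}$ points with levels above $x-4\delta$ before it adds one with level above $x+\delta'$.* This follows from Lemma 6.1, since $N(x-4\delta)/N(x+\delta')\le n^{10\delta+o(1)}$.

Start from a point with level in $(x,x+\delta']$. By (i) and (T1), its tree path to the first invaded point above level $x+\delta'$ has only short edges. By (ii) and (iii), this path has $O(n^{11\delta})$ edges.

Finally, apply Lemma 6.1 with $y=-2$ and $y'=0$. With probability $1-O(n^{-2})$, every point is within distance $n^\delta$ of a point with positive level. Concatenating a bounded number of these paths proves the claim. Only (4.2), (4.3) and Lemma 6.1 were used, and they also hold for total intensity $n$. ∎

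From now on, fix such a $\delta$ with $12\delta<\eta$.

### 6.3. From level $x_*+\delta$ to the most central points

**Proposition 6.3.** *For every sufficiently small $\alpha>0$, there are $N_0$ and $C$ such that the following holds for large $n$ and all $N_0\le N\le N(x_*+\delta)$. With probability at least $1-C/N$, every point of $A_{2N}$ is joined to $A_N$ by a tree path with at most $N^{3\alpha}/\varepsilon_N$ edges, all of whose labels are at most $CN^\alpha\varepsilon_N$.*

**Proof.** Put $N'=N^{1+\alpha}$ and $N''=N^{1+2\alpha}$. Take $\alpha$ small enough that $y(N'')\ge x_*+\delta/2$ and $y(N/2)\le y(N')+\delta_1$.

Choose $t$ with $\nu(y(N'),t)=1$. By Lemmas 4.2 and 4.4,
$$t\asymp\varepsilon_{N'}\le N^\alpha\varepsilon_N.$$
Let $v$ be a fixed point with level in $(y(2N),y(N)]$.

*Step 1: $v$ is connected to $A_N$ in $G_t$.* Put $\beta=\alpha(3\theta_--1)/3$ and $L=N^\beta/\varepsilon_N$. Consider paths from $v$ to $A_N\setminus A_{N/2}$ with at most $L$ edges and interior levels at most $y(N')$. By Lemmas 4.3 and 4.4, their expected number is at least
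$$cLN\varphi_N^2=cN^\beta.$$

Suppose such a path is not isolated. A second path, which also starts at $v$, then provides either a detour or a branch from an interior point to another endpoint.

By (4.7), $N'\varphi_{N'}^3\le N^{1-3\beta}\varphi_N^3$. Lemma 4.5 therefore bounds the expected number of paths with a branch by
$$CL^3\varphi_N(N\varphi_N)^2N'\varphi_{N'}^3\le C.$$
A path with a detour is a diagram with one cycle, $e\le4$ edges and $e-1$ unpinned vertices. Each unpinned vertex contributes at most $CN\varphi_N^{\deg}$. The expected number of these diagrams is at most
$$C(L\varphi_N^2)^eN^{e-1}\le CN^{4\beta-1}\le C.$$
By Lemma 5.2, the connection fails with probability at most $Ce^{-cN^\beta}$.

*Step 2: paths outside $A_{N''}$ are short.* We have $\varepsilon_{N''}/\varepsilon_{N'}\ge N^{\alpha(1-2\theta_+)}$. For large $N_0$, (4.11) thus gives $\nu(y(N''),t)\le e^{-\varepsilon_N}$.

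Put $L'=10\log N/\varepsilon_N$. The expected number of paths in $G_t$ with more than $L'$ edges, endpoints in $A_{N''}$ and interior outside $A_{N''}$ is at most
$$C(N''\varphi_{N''})^2\sum_{j>L'}e^{-j\varepsilon_N}\le C/N.$$

*Step 3: few points of $A_{N''}$ are invaded.* Put $h=3N^{2\alpha}\log N$. By Lemma 6.1, with probability at least $1-2N^{-3}$, Prim's algorithm from $v$ adds fewer than $h$ points of $A_{N''}$ before reaching $A_N$.

The region of starting points has $\mu$-measure $N$. By the Mecke formula, all three conclusions hold for every $v\in A_{2N}\setminus A_N$ with probability at least $1-C/N$. By (T1), the tree path from $v$ to the first invaded point of $A_N$ then lies in $G_t$. It has at most $hL'\le N^{3\alpha}/\varepsilon_N$ edges. ∎

### 6.4. Completing the proofs

Take $3\alpha<1-2\theta_+$, and apply Proposition 6.3 at the scales $N=2^iK$, where $K\ge N_0$. By (4.7), $\ell\varepsilon_N\ge N^{1-2\theta_+}$. By (4.9), $\ell\varepsilon_N\to N^{1/\Delta}$ for fixed $N$. Summing over the scales by dominated convergence, and using Proposition 6.2, we obtain
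$$\limsup_n\mathbb P\Big(\max_{v\in\omega}\operatorname{dist}(v,A_K)>CK^{3\alpha-1/\Delta}\ell\Big)\le\frac CK. \tag{6.2}$$
The convergence proved in Section 5 now gives
$$\mathbb P\Big(\sup_iD(i,V_K)>CK^{3\alpha-1/\Delta}\Big)\le\frac CK. \tag{6.3}$$

Hence $\mathcal M_\tau$ is almost surely compact. For each $K$, the finite space $\ell^{-1}A_K$ converges in distribution to $(V_K,D)$. By (6.2) and (6.3), these finite spaces approximate the whole spaces as $K\to\infty$. So the rescaled MST of $\omega$ converges to $\mathcal M_\tau$. As a Gromov–Hausdorff limit of trees with vanishing edge lengths, $\mathcal M_\tau$ is a real tree. This completes the proof of Proposition 2.1.

**Proof of Theorem 1.2(a) and (b).** Let $M^\circ$ be the subtree of the MST of $\omega$ spanned by the points with level above $x_*+\delta$. Whp there are at most $n^{1-x_*^2}=n^{1/\sigma^2}$ such points. Since $\sigma>5/3$ and $\Delta>3$,
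$$1/\sigma^2+\eta<9/25+1/15<0.43.$$
Thus $M^\circ$ has at most $n^{0.43}$ vertices whp.

Whp $n\le|\omega|\le n+2n^{0.55}$. Delete $|\omega|-n$ uniformly chosen points to obtain the i.i.d. sample. Whp no point of $M^\circ$ is deleted, and then $M^\circ\subset M_n$ by (T3).

A Poisson variable of mean $n$ equals $n$ with probability at least $cn^{-1/2}$. The conclusion of Proposition 6.2 therefore holds whp for $M_n$ as well. So both trees lie within distance $n^{12\delta}=o(\ell)$ of their common subtree $M^\circ$. This proves (a).

For (b), $R_n(i,j)$ is the length of the longest edge on the tree path between points $i$ and $j$. This path lies in $M^\circ$ whp. Let $r_n$ be the length corresponding to label $0$. An edge of length $r$ and label $t$ satisfies
$$\frac{r^2}{r_n^2}-1=\frac{\sigma t}{(1-bs_n)\sqrt{2d\log n}}.$$
Part (b) now follows from the convergence of $\Psi_n$. ∎

**Proof of Corollary 1.3.** Fix $n$ and let $d\to\infty$. The three terms on the right of
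$$(u-v)^2-2=(u^2-1)+(v^2-1)-2uv$$
are uncorrelated for independent coordinates $u,v$. By the central limit theorem, the squared distances, after a common affine normalization, converge jointly to
$$a(Z_i+Z_j)+Z_{ij},\qquad i<j,$$
where all the $Z$'s are independent standard Gaussians.

The model of Theorem 1.2 with $p=a^{-2}$ has the same limit: the norms supply the $Z_i$, and the inner products of the directions supply the $Z_{ij}$. The limit has no ties, and the MST depends only on the order of the distances. We may therefore choose $d_0(n)\ge n$ such that, for $d\ge d_0(n)$, both tree laws are within total variation distance $1/n$ of the limiting law. Now apply Theorem 1.2(a). ∎

## 7. Proofs: Fractal dimension

We prove Theorem 1.2(c). Throughout, $N$ ranges over powers of two and $\alpha>0$ is small.

### 7.1. Upper bound on the Minkowski dimension

By (6.3) and the Borel–Cantelli lemma, almost surely $V_N$ is a $CN^{3\alpha-1/\Delta}$-net for all large $N$. Also $|V_N|\sim N$. The upper Minkowski dimension is therefore at most $(1/\Delta-3\alpha)^{-1}$. Let $\alpha\to0$.

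### 7.2. Lower bound on the Minkowski dimension

Fix $\zeta>0$. Apply Proposition 6.3 at all scales $N\ge N_1$, where $N_1$ is large, and apply Lemma 5.3 to $A_{N_1}$. For $N_2$ large, this gives an event of probability at least $1-\zeta$ on which, for every $N\ge N_2$ in the range of Proposition 6.3, the set $A_{2N}$ is connected in $G_t$ with $t=CN^\alpha\varepsilon_N$. On this event, the tree paths between points of $A_{2N}$ lie in $G_t$.

Fix such an $N$ and put $L=N^{-2\alpha}/\varepsilon_N$. Then $\nu(x^+,t)^L\le C$. For large $n$, Lemma 4.5 bounds the expected number of pairs in $A_{2N}\setminus A_N$ joined in $G_t$ by at most $L$ edges by
$$CL(N\varphi_N)^2=CN^{1-2\alpha}.$$
By Markov's inequality, there are at least $N/4$ such pairs with probability at most $CN^{-2\alpha}$.

Take a union bound over $N_2\le N\le N_3$, let $n\to\infty$, and then let $N_3\to\infty$. With probability at least $1-\zeta-CN_2^{-2\alpha}$, for every $N\ge N_2$, fewer than $N/4$ pairs in $V_{2N}\setminus V_N$ have $D$-distance less than $\frac12N^{-2\alpha-1/\Delta}$.

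Since $\zeta$ is arbitrary and $N_2$ may be increased, this holds almost surely for all large $N$. Remove one point from each such pair. For large $N$, at least $N/2$ points remain, at mutual distances at least $\frac12N^{-2\alpha-1/\Delta}$. The lower Minkowski dimension is thus at least $(1/\Delta+2\alpha)^{-1}$. Letting $\alpha\to0$ completes the proof. ∎

## 8. Open problems

As in [8], our convergence carries no mass measure. It gives the limit law of the diameter, but not that of the distance between two uniformly chosen points.

**Problem 8.1.** Prove Theorem 1.2(a) in the Gromov–Hausdorff–Prokhorov topology, with the uniform measure on the sample.

For $p>9/4$, the integral $\int\varphi^3dm$ is dominated by a level below $1$, which contains polynomially many points. No single hub should then be visible. Taking $(\int\varphi^3dm)^{-2/3}$ as the distance scale suggests the following.

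**Conjecture 8.2.** *For $p>9/4$ and $d/\log n\to\infty$, the rescaled tree $M_n$ converges to the complete-graph limit of [2], with diameter exponent*
$$\frac{3-\sigma}{3\sigma(3\sigma-1)}.$$

This exponent agrees with $\eta=1/15$ at $p=9/4$, and it tends to $1/3$ as $p\to\infty$.

**Problem 8.3.** Find the phase diagram when $d/\log n$ tends to a finite positive limit.

## References

1. L. Addario-Berry, N. Broutin and B. Reed, Critical random graphs and the structure of a minimum spanning tree, *Random Structures Algorithms* 35 (2009).
2. L. Addario-Berry, N. Broutin, C. Goldschmidt and G. Miermont, The scaling limit of the minimum spanning tree of the complete graph, *Ann. Probab.* 45 (2017).
3. L. Addario-Berry and S. Sen, Geometry of the minimal spanning tree of a random 3-regular graph, arXiv:1810.03802.
4. M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, *J. Stat. Phys.* 36 (1984).
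5. D. Aldous and V. Limic, The entrance boundary of the multiplicative coalescent, *Electron. J. Probab.* 3 (1998).
6. A. D. Barbour and T. C. Brown, Stein's method and point process approximation, *Stochastic Process. Appl.* 43 (1992).
7. S. Bhamidi, R. van der Hofstad and S. Sen, The multiplicative coalescent, inhomogeneous continuum random trees, and new universality classes for critical random graphs, arXiv:1508.04645.
8. S. Bhamidi and S. Sen, Geometry of the minimal spanning tree in the heavy-tailed regime: new universality classes, arXiv:2009.10696.
9. B. Bollobás, S. Janson and O. Riordan, The phase transition in inhomogeneous random graphs, *Random Structures Algorithms* 31 (2007).
10. L. A. Braunstein, S. V. Buldyrev, R. Cohen, S. Havlin and H. E. Stanley, Optimal paths in disordered complex networks, *Phys. Rev. Lett.* 91 (2003).
11. C. Garban, G. Pete and O. Schramm, The scaling limits of the minimal spanning tree and invasion percolation in the plane, *Ann. Probab.* 46 (2018).
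12. S. Janson, Poisson approximation for large deviations, *Random Structures Algorithms* 1 (1990).
13. G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2018.
14. S. Liu, S. Mohanty, T. Schramm and E. Yang, Testing thresholds for high-dimensional sparse random geometric graphs, arXiv:2111.11316.
15. C. M. Newman, Y. Rinott and A. Tversky, Nearest neighbors and Voronoi regions in certain point processes, *Adv. Appl. Probab.* 15 (1983).
16. M. D. Penrose, The random minimal spanning tree in high dimensions, *Ann. Probab.* 24 (1996).
17. M. Radovanović, A. Nanopoulos and M. Ivanović, Hubs in space: popular nearest neighbors in high-dimensional data, *J. Mach. Learn. Res.* 11 (2010).
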